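\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Alt}{\mathfrak{A}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Ha}{\mathrm{Ha}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Dormant opers and badly approximable algebraic series]{Dormant opers and badly approximable \\ algebraic series of prescribed degree}
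\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study continued fractions of algebraic Laurent series over finite fields. Let $p > 3000$ be a prime and $d \geq 2$ an integer prime to $p$. We prove that, over every sufficiently large finite field of characteristic $p$, there is an algebraic Laurent series of degree exactly $d$ whose partial quotients have degree at most $2$. In particular, the cubic series of Baum and Sweet has an analogue in each of these characteristics. The series are attached to torsion points on elliptic curves. By Frobenius descent, a partial quotient of larger degree would produce a dormant oper defined over the ground field. We then analyze the monodromy of dormant opers on the five-pointed line and show that the curve can be chosen so that no such oper exists.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\F_q$ be a finite field of characteristic $p$. Every Laurent series $\xi \in \F_q(\!(t^{-1})\!)$ that is not a rational function has a unique {\it continued fraction expansion}
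\begin{equation}
\xi = c_0 + \cfrac{1}{c_1 + \cfrac{1}{c_2 + \cdots}},
\end{equation}
where $c_i \in \F_q[t]$, and $\deg c_i \geq 1$ for $i \geq 1$. The polynomials $c_1, c_2, \dots$ are the {\it partial quotients} of $\xi$, and $\xi$ is called {\it badly approximable} if their degrees are bounded.

It is not known whether a real algebraic number of degree at least $3$ can be badly approximable (cf.~\cite{Khi}). For Laurent series this does happen. L. E. Baum and M. M. Sweet found a cubic series over $\F_2$ whose partial quotients have degree at most $2$ (cf.~\cite{BS}). W. H. Mills and D. P. Robbins then gave non-quadratic examples in every odd characteristic (cf.~\cite{MR}), and further families were constructed in \cite{LR} and \cite{LY}; see also \cite[\S\,3]{AB} for their role in Littlewood's problem. These examples in odd characteristic come from continued fractions with an explicit pattern. They satisfy equations of degree $p^N+1$ for some $N \geq 1$, and the constructions do not allow one to choose the algebraic degree independently of $p$.

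This leaves the problem of {\it which degrees occur in a given characteristic}. Its first case asks for a badly approximable cubic series, and to our knowledge none was known in large characteristic. In the present paper we solve the problem for all primes $p > 3000$ and all degrees prime to $p$.

Our series are obtained from curves of genus one of the form
\begin{equation} \label{EqCurve}
E : y^2 = f(t) := t(t-1)(t-\lambda)(t-\mu).
\end{equation}
A {\it level-$d$ structure} on $E$ is a point of order $2d$ together with a $d$-th root of a certain constant (cf. Definition~\ref{DefLevel}). When defined over $\F_q$, it determines a series $\xi \in \F_q(\!(t^{-1})\!)$ of degree $d$ (cf. \eqref{EqXi}). The approximation of $\xi$ by rational functions turns out to be governed by the differential equations
\begin{equation} \label{EqOper}
f \psi'' + \frac{1}{2} f' \psi' = \left( \frac{a^2-1}{4}\, t^2 + B_1 t + B_0 \right) \psi, \qquad a \in \F_p^\times .
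\end{equation}
Such an equation is called {\it dormant} if its $p$-curvature vanishes. For given $f$, only finitely many of them are dormant. We say that $f \in \F_q[t]$ is {\it oper-free over $\F_q$} if none of the dormant ones has its coefficients $B_0, B_1$ in $\F_q$. Our first result is the following criterion.

\begin{intthm}[cf. Theorem~\ref{ThCrit}] \label{ThA}
Let $p$ be odd and $d \geq 2$ prime to $p$. Suppose that $f$ is oper-free over $\F_q$. Then the series associated to any level-$d$ structure on $E$ defined over $\F_q$ has degree $d$ over $\F_q(t)$, and its partial quotients have degree at most $2$.
\end{intthm}

The proof rests on two known principles. The first is that, for a series of this kind, very good approximations come in chains generated by Frobenius, and the first member of a chain is controlled by differentiation (cf.~\cite{Osg}, \cite{Vol}, \cite{dM}). The second is that the extremal case of such a differential estimate is a dormant oper. We refer to \cite{Mzk} and \cite{Oss} for this principle in terms of ramified maps, to \cite{JP} for vector bundles, and to \cite{Wak2} for parabolic bundles. In our situation the extremal case is the only one that can start a harmful chain.

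The second part of the paper concerns the existence of oper-free quartics. For $1 \leq a \leq (p-1)/2$, the dormant equations \eqref{EqOper} form a covering of degree $a(p-a)/2$ of the $(\lambda, \mu)$-plane. We need one Frobenius element acting without fixed points on all these coverings at once, and their irreducibility is not enough for that. We show that for $a \geq 2$ every primitive quotient of the monodromy action is built from an alternating group (cf. Proposition~\ref{PrPrim}). This leads to the following assertion.

\begin{intthm}[cf. Theorem~\ref{ThFree}] \label{ThB}
Let $p > 3000$ and let $d \geq 2$ be prime to $p$. Then there is a constant $\epsilon > 0$ with the following property: for every sufficiently large power $q$ of $p$, there are at least $\epsilon q^2$ pairs $(\lambda, \mu) \in \F_q^2$ such that $f$ is separable and oper-free over $\F_q$, and $E$ has a level-$d$ structure defined over $\F_q$.
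\end{intthm}

Combining these two theorems, we obtain our main result.

\begin{intthm}[cf. Corollary~\ref{CorMain}] \label{ThC}
Let $p > 3000$ be a prime and $d \geq 2$ an integer prime to $p$. Then, for every sufficiently large power $q$ of $p$, there exists $\xi \in \F_q(\!(t^{-1})\!)$ of degree exactly $d$ over $\F_q(t)$ all of whose partial quotients have degree at most $2$.
\end{intthm}

Finally, we comment on the hypotheses. The bound on $p$ is used only in Proposition~\ref{PrPrim}, whose proof quotes two theorems on primitive groups that depend on the classification of finite simple groups. We do not settle the problem for the remaining primes, nor for degrees divisible by $p$. Theorem~\ref{ThA}, however, applies to every odd prime, and its hypothesis can be tested by a finite computation.

\subsection*{Notation and Conventions}
We fix an odd prime $p$ and an integer $d \geq 2$ prime to $p$, and we put $h := (p-1)/2$. Note that $h = -1/2$ in $\F_p$. The letter $q$ denotes a power of $p$.

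Write $\ord$ for the valuation of $\F_q(\!(t^{-1})\!)$ with $\ord(t^{-1}) = 1$. If $X/Y$ is a convergent of $\xi$ in lowest terms and the next partial quotient has degree $\delta$, then
\begin{equation} \label{EqConv}
\ord(\xi - X/Y) = 2 \deg Y + \delta .
\end{equation}

Denote by $\Mb_{0,r}$ (resp., $\M_{0,r}$) the moduli scheme over $\F_p$ of $r$-pointed stable (resp., smooth) curves of genus $0$. We identify $\M_{0,5}$ with the space of pairs $(\lambda,\mu)$ for which $0, 1, \lambda, \mu, \infty$ are distinct. The symmetric and alternating groups on $m$ letters are denoted by $\Sym_m$ and $\Alt_m$.

\section{Dormant opers on pointed projective lines} \label{S2}

This section collects the facts on dormant $\mathrm{PGL}_2$-opers that we shall use. They are the dormant torally indigenous bundles of \cite{Mzk}; other accounts are given in \cite{Oss} and \cite{Wak1}.

\subsection{Fuchsian equations}

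Let $k$ be a field of characteristic $p$, and let $x_1, \dots, x_r$ ($r \geq 3$) be distinct points of $\PP^1(k)$, one of which is $\infty$. Consider second-order Fuchsian equations over $k(t)$ that are nonsingular outside these points and whose local exponents lie in $\F_p$. We identify two equations if they differ by a substitution $\psi \mapsto g \psi$, where $g \in k(t)^\times$ has its zeros and poles among the $x_i$.

Let $\theta = (\theta_1, \dots, \theta_r) \in (\F_p^\times/\{\pm 1\})^r$. The class of an equation whose exponents at $x_i$ differ by $\pm\theta_i$ is called an {\bf oper of type $\theta$}. These classes are the $\mathrm{PGL}_2$-opers of radii $\theta_i/2$ on the pointed line, and they form an affine space of dimension $r-3$.

An oper is {\bf dormant} if its $p$-curvature vanishes. By Cartier's theorem (cf.~\cite[Theorem 5.1]{Kat}), this holds if and only if the equation has two solutions with nonzero Wronskian in $k(t)$, or equivalently in some finite separable extension of $k(t)$.

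\begin{lemma} \label{LemLocal}
Let $\tau$ be a local coordinate at $x_i$. For each of the two local exponents $e$ at $x_i$, a dormant equation of type $\theta$ has a solution in $k(\!(\tau)\!)$ whose order is any prescribed integer congruent to $e$ modulo $p$.
\end{lemma}

\begin{proof}
The solutions in $k(\!(\tau)\!)$ form a $2$-dimensional vector space over the complete field $k(\!(\tau^p)\!)$. Since $k(\!(\tau)\!)$ has the same residue field, the orders of the nonzero solutions fill exactly two residue classes modulo $p$. Each class is a root of the indicial equation, so both roots occur.
\end{proof}

\subsection{The moduli space of dormant opers}

The notion of an oper extends to pointed stable curves. The opers of type $\theta$ form a torsor over $\Mb_{0,r}$ under the logarithmic cotangent bundle. The dormant ones form a (possibly empty) closed subscheme $\D_\theta$ of this torsor. The following theorem is due to S. Mochizuki (cf.~\cite[Introduction, Theorem 1.3, and Chap.~II, Theorem 2.8]{Mzk}; see also \cite[Chap.~7]{Wak1} for the gluing).

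\begin{thm} \label{ThMzk}
\begin{itemize}
\item[(i)]
$\D_\theta$ is smooth over $\F_p$. The projection $\D_\theta \to \Mb_{0,r}$ is finite and flat, and it is \'etale over the points classifying totally degenerate curves.
\item[(ii)]
Let $\Delta$ be the boundary divisor of $\Mb_{0,r}$ corresponding to a partition $\theta = (\theta', \theta'')$. Then gluing at the node defines a morphism over $\Delta$
\[
\coprod_{u \in \F_p^\times/\{\pm 1\}} \D_{(\theta', u)} \times \D_{(u, \theta'')} \longrightarrow \D_\theta |_\Delta
\]
that is bijective on geometric points.
\item[(iii)]
Let $r = 3$, and represent $\theta_1, \theta_2, \theta_3$ by integers in $[1, p-1]$ with odd sum. Then $\D_\theta$ is a single point if
\[
|\theta_1 - \theta_2| < \theta_3 < \theta_1 + \theta_2 < 2p - \theta_3,
\]
and it is empty otherwise.
\end{itemize}
\end{thm}

\begin{cor} \label{CorIrr}
If $r = 4$ and $\D_\theta$ is nonempty, then $\D_\theta$ is geometrically irreducible.
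\end{cor}

\begin{proof}
The logarithmic cotangent bundle of $\Mb_{0,4} \cong \PP^1$ is $\mathcal{O}(1)$. Every torsor under it is trivial, so its total space is the complement of a point in $\PP^2$. Hence the proper smooth curve $\D_\theta$ is a smooth plane curve, and it is geometrically irreducible.
\end{proof}

\subsection{Opers associated to a quartic} \label{SSQuartic}

Let $E$ be the family of smooth proper curves over $\M_{0,5}$ defined by \eqref{EqCurve}. We take $O := (0,0)$ as its origin, so that $\iota : (t,y) \mapsto (t,-y)$ is multiplication by $-1$. Denote by $P$ the point at infinity where $y/t^2 = 1$; the other one is $-P$. The vector field $\partial := y \, \frac{d}{dt}$ has neither zeros nor poles on $E$. It satisfies $\partial^p = \Ha \cdot \partial$, where the function $\Ha$ on $\M_{0,5}$ is the Hasse invariant.

The left-hand side of \eqref{EqOper} equals $\partial^2 \psi$. The exponents of this equation are $0, 1/2$ at each root of $f$ and $(1 \pm a)/2$ at $\infty$. As $(B_0, B_1)$ varies, it runs exactly once through the opers of type $(h,h,h,h,a)$. We set
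\begin{equation}
Y_a := \D_{(h,h,h,h,a)} \qquad (a = 1, \dots, h).
\end{equation}

\begin{defi}
Let $(\lambda, \mu) \in \M_{0,5}(\F_q)$. We say that $f$ is {\bf oper-free over $\F_q$} if, for every $a = 1, \dots, h$, the fiber of $Y_a$ over $(\lambda, \mu)$ has no $\F_q$-rational point.
\end{defi}

\begin{lemma} \label{LemOne}
For $a = 1$, the equation \eqref{EqOper} is dormant if and only if $B_1 = 0$ and $B_0^h = \Ha$.
\end{lemma}

\begin{proof}
If the equation is dormant, then by Lemma~\ref{LemLocal} it has a solution $\psi = 1 + c\, t^{-1} + \cdots$ at $\infty$. The series $\partial^2\psi$ has no pole there, so $B_1 = 0$.

Suppose that $B_1 = 0$. Then $\partial$ acts on the basis $(\psi, \partial \psi)$ of the associated differential module by a nonzero constant matrix $J$ with $J^2 = B_0$. The $p$-curvature evaluated on $\partial$ is therefore $J^p - \Ha \cdot J = (B_0^h - \Ha) J$.
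\end{proof}

\section{Frobenius descent of rational approximations} \label{S3}

In this section we construct the series $\xi$ and prove Theorem~\ref{ThA}.

\subsection{The series attached to a level structure} \label{SSSeries}

Denote by $\M^\circ \subseteq \M_{0,5}$ the open subscheme where $2dP \neq O$. Let $S$ be a point of exact order $2d$ on a fiber of $E$ over $\M^\circ$. There is a unique rational function $\varphi_S$ with
\begin{equation}
\dv (\varphi_S) = d \cdot (S) - d \cdot (-S), \qquad \varphi_S(O) = 1 .
\end{equation}
The product $\varphi_S \cdot \iota(\varphi_S)$ is constant, hence equal to $1$. Also, $\varphi_S$ is a unit at $P$.

\begin{defi} \label{DefLevel}
A {\bf level-$d$ structure} on a fiber of $E$ over $\M^\circ$ is a pair $(S, \gamma)$, where $S$ is a point of exact order $2d$ and $\gamma$ is a scalar with $\gamma^d = \varphi_S(P)$.
\end{defi}

For the rest of this section, we fix $(\lambda, \mu) \in \M^\circ(\F_q)$ and a level-$d$ structure $(S, \gamma)$ defined over $\F_q$, and we write $S = (t_S, y_S)$. Expansion at $P$ embeds $\F_q(E)$ into $\F_q(\!(t^{-1})\!)$. By Hensel's lemma there is a series $\rho \in \F_q[\![t^{-1}]\!]$ with constant term $\gamma$ such that $\rho^d = \varphi_S$.

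The divisor class of $(S) - (-S)$ has exact order $d$. Hence $L := \F_q(E)(\rho)$ is the function field of a geometrically connected \'etale covering $\pi : \widetilde{E} \to E$ of degree $d$. The involution $\iota$ extends to $L$ by $\iota(\rho) = \rho^{-1}$. We define
\begin{equation} \label{EqXi}
\alpha := y \cdot \frac{1+\rho}{1-\rho}, \qquad \xi := \frac{\alpha - y_S}{t - t_S} .
\end{equation}

\begin{lemma} \label{LemDeg}
The series $\xi$ has degree $d$ over $\F_q(t)$.
\end{lemma}

\begin{proof}
The field $\F_q(t, \xi) = \F_q(t, \alpha)$ is fixed by $\iota$. Since $\rho = (\alpha - y)/(\alpha + y)$, adjoining $y$ to it gives $L$. Hence it has index $2$ in $L$, and $[L : \F_q(t)] = 2d$.
\end{proof}

\subsection{The descent}

Consider the subset
\[
\W := \{ \rho^j g \mid j \in \Z, \ \gcd(j,d) = 1, \ g \in \F_q(E)^\times, \ g \cdot \iota(g) = 1 \}
\]
of $L^\times$. No element of $\W$ lies in $\F_q(E)$; in particular, none is constant. The divisor of $w = \rho^j g \in \W$ on $\widetilde{E}$ is $\pi^* D_w$, where
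\[
D_w := j \cdot (S) - j \cdot (-S) + \dv(g).
\]
Denote by $n(w)$ the degree of the positive part of $D_w$, so that $n(w) \geq 1$.

\begin{prop} \label{PrDescent}
Suppose that $f$ is oper-free over $\F_q$. Then $\ord(w-1) \leq n(w)$ for every $w \in \W$.
\end{prop}

\begin{proof}
Suppose the contrary, and choose a counterexample $w = \rho^j g$ for which $n := n(w)$ is minimal. Put $m := \ord(w-1)$, so that $m \geq n+1$.

First, we show that $\partial w \neq 0$. Otherwise $w = w_1^p$ for some $w_1 \in L$. Choose $j_1$ with $p j_1 \equiv j \pmod d$. The $p$-th power of $g_1 := w_1 \rho^{-j_1}$ lies in $\F_q(E)$. As $L/\F_q(E)$ is separable, $g_1$ itself lies in $\F_q(E)$. Moreover, $(g_1 \cdot \iota(g_1))^p = 1$, so $w_1 \in \W$. We have $\ord(w_1 - 1) = m/p$ and $n(w_1) = n/p$, which contradicts the minimality of $n$.

Next, consider the nonzero differential $\eta := \mathrm{d}w/w$. Since $w^d \in \F_q(E)$, it is a differential on $E$, and $\iota^* \eta = -\eta$. Its poles are simple and lie in the support of $D_w$, which has at most $2n$ geometric points. On the other hand, $\eta$ vanishes to order at least $m-1 \geq n$ at $P$, and hence also at $-P$. As $\dv(\eta)$ has degree $0$, all these estimates are equalities. Thus:
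\begin{itemize}
\item
all zeros and poles of $w$ are simple;
\item
$m = n+1$, and the divisor of zeros of $\eta$ is $n \cdot (P) + n \cdot (-P)$.
\end{itemize}
It follows that $w : \widetilde{E} \to \PP^1$ is \'etale outside $\pi^{-1}(\{\pm P\})$. Also, $p \nmid m$, because $\eta$ has order exactly $m-1$ at $P$.

Now put $Q := w/\partial w$. This function on $E$ is invariant under $\iota$, and its only poles are $\pm P$, each of order $n$. Hence $Q$ is a polynomial of degree $n$ in $\F_q[t]$. Consider $-1/2$ times the Schwarzian derivative of $w$ with respect to $\partial$:
\begin{equation}
V := -\frac{1}{2} \left( \frac{\partial^3 w}{\partial w} - \frac{3}{2} \Big( \frac{\partial^2 w}{\partial w} \Big)^2 \right) = \frac{2 Q \, \partial^2 Q - (\partial Q)^2 + 1}{4 Q^2} .
\end{equation}
The second expression shows that $V \in \F_q(t)$. The first is unchanged under $w \mapsto 1/w$, and shows that $V$ is regular wherever $w$ is \'etale. Hence $V$ is a polynomial. Since $y = t^2 + \cdots$ at $P$, the second expression gives $\deg V \leq 2$, and the coefficient of $t^2$ in $V$ is
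\[
\frac{2n(n+1) - n^2}{4} = \frac{m^2-1}{4} .
\]
So $\partial^2 \psi = V \psi$ is an equation \eqref{EqOper} over $\F_q$, with $a = m \in \F_p^\times$. It has the solutions $(\partial w)^{-1/2}$ and $w \cdot (\partial w)^{-1/2}$. They lie in a separable extension of $\F_q(t)$, and their Wronskian with respect to $\partial$ is $1$. Therefore the equation is dormant, contrary to the assumption on $f$.
\end{proof}

\subsection{Bounding the partial quotients}

\begin{thm}[cf. Theorem~\ref{ThA}] \label{ThCrit}
Suppose that $f$ is oper-free over $\F_q$. Then $\xi$ has degree $d$ over $\F_q(t)$, and its partial quotients have degree at most $2$.
\end{thm}

\begin{proof}
The first assertion is Lemma~\ref{LemDeg}. Let $X/Y$ be a convergent of $\xi$ and $\delta$ the degree of the next partial quotient. We set
\[
z := y_S + (t - t_S) \frac{X}{Y}, \qquad w := \rho^{-1} \cdot \frac{z-y}{z+y} \in \W, \qquad e := \ord(1-\rho) \geq 0 .
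\]
By \eqref{EqConv}, we have $\ord(z - \alpha) = 2 \deg Y + \delta - 1 \geq 0$. Both $\alpha + y = 2y/(1-\rho)$ and $\alpha - y = 2y\rho/(1-\rho)$ have order $-2-e$, hence so do $z + y$ and $z - y$. The identity
\[
w - 1 = \rho^{-1} \cdot \frac{2y\,(z-\alpha)}{(z+y)(\alpha+y)}
\]
therefore gives
\begin{equation} \label{EqOrd}
\ord(w-1) = 2 \deg Y + \delta + 1 + 2e .
\end{equation}

The function $Y \cdot (z-y)$ on $E$ is regular outside $\pm P$, and it has a pole of order $\deg Y + 2 + e$ at each of these two points. It vanishes at $S$. So its divisor of zeros is $(S) + Z$, where $Z$ is effective of degree $2 \deg Y + 3 + 2e$. It follows that $D_w = Z - \iota(Z)$, and hence
\begin{equation} \label{EqHeight}
n(w) \leq 2 \deg Y + 3 + 2e .
\end{equation}
By \eqref{EqOrd}, \eqref{EqHeight} and Proposition~\ref{PrDescent}, we obtain $\delta \leq 2$.
\end{proof}

\section{Monodromy of dormant opers} \label{S4}

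Throughout this section, we fix an integer $a$ with $2 \leq a \leq h$. We study the monodromy of $Y_a \to \Mb_{0,5}$ by restricting this covering to two boundary divisors.

\subsection{Rows and columns}

Let $o \in \Mb_{0,5}$ be the point classifying the chain of three lines whose middle component carries the marking $\infty$, and whose outer components carry the markings $\{0,1\}$ and $\{\lambda,\mu\}$. By Theorem~\ref{ThMzk}, (i), $Y_a$ is \'etale over an open neighborhood $U$ of $o$. Denote by $\Omega$ its geometric fiber over $o$, and by $G_a$ the image of $\pi_1(U)$ in the group of permutations of $\Omega$. As a permutation group, $G_a$ is the Galois group of the generic fiber of $Y_a$ over $\F_p(\lambda,\mu)$.

By Theorem~\ref{ThMzk}, (iii), $\D_{(h,h,u)}$ is a single point for every $u \in \F_p^\times/\{\pm 1\}$. Hence, by Theorem~\ref{ThMzk}, (ii), $\Omega$ is the set of pairs $(u,v)$ of types at the two nodes for which $\D_{(u,v,a)} \neq \emptyset$. Every element of $\F_p^\times/\{\pm 1\}$ has exactly one representative of each parity in $[1,p-1]$. So we may write
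\begin{equation} \label{EqOmega}
\Omega = \left\{ (u,v) \in \Z^2 \ \middle| \ \begin{matrix} u \equiv 1, \ v \equiv a \pmod 2, \\ |u-v| < a < u+v < 2p-a \end{matrix} \right\} .
\end{equation}
We call the fibers of $(u,v) \mapsto u$ the {\bf rows} and those of $(u,v) \mapsto v$ the {\bf columns}. Row $u$ has $\min\{u, p-u, a\}$ elements, and column $v$ has $\min\{v, p-v, a\}$ elements. In particular,
\begin{equation} \label{EqSize}
\sharp \Omega = \sum_{i=1}^{h} \min\{i, a\} = \frac{a(p-a)}{2} \leq \frac{p^2}{8}.
\end{equation}

Let $\Delta \cong \Mb_{0,4}$ be the boundary divisor through $o$ along which the first node persists. Denote by $R \subseteq G_a$ the image of the geometric fundamental group of $\Delta \cap U$. The second node gives, in the same way, a subgroup $C \subseteq G_a$. By Theorem~\ref{ThMzk}, (i) and (ii), each of $R$ and $C$ is, as a permutation group, the geometric monodromy group of
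\begin{equation} \label{EqBoundary}
\coprod_{u \in \F_p^\times/\{\pm 1\}} \D_{(u,a,h,h)} \longrightarrow \Mb_{0,4} .
\end{equation}

\begin{prop} \label{PrRows}
The orbits of $R$ are the rows, and the orbits of $C$ are the columns. The group generated by $R$ and $C$ acts transitively on $\Omega$.
\end{prop}

\begin{proof}
The first assertion follows from Corollary~\ref{CorIrr}. For the second, it suffices to find a column meeting both row $u$ and row $u+2$, for each odd $u$ with $1 \leq u \leq p-4$. By \eqref{EqOmega}, column $v$ does so if
\[
\max\{u+3-a, \ a-u+1\} \leq v \leq \min\{u+a-1, \ 2p-a-u-3\} .
\]
All four bounds are congruent to $a$ modulo $2$. Since $2 \leq a \leq h$, neither lower bound exceeds either upper bound. So such a $v$ exists.
\end{proof}

\subsection{Inertia elements}

The next estimate is useful when $a$ is small compared with $p$.

\begin{prop} \label{PrSupport}
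Each of the groups $R$ and $C$ is generated by elements that move at most $a(a-1)$ points of $\Omega$.
\end{prop}

\begin{proof}
We use the coordinate $x$ on $\M_{0,4}$ for which the points of types $a, u, h, h$ are $0, \infty, 1, 1/x$, respectively. Put $g := (1-t)(1-xt)$ and $s_u := ((a-1)^2 - u^2)/4$. The $h$ elements $s_u \in \F_p$ are distinct. The opers of type $(u,a,h,h)$ are represented by the equations
\begin{equation} \label{EqHeun}
t g \psi'' + \Big( (1-a) g + \frac{1}{2} t g' \Big) \psi' + (x s t - B) \psi = 0
\end{equation}
with $s = s_u$, where $B$ is the accessory parameter. A power series $\sum_{n \geq 0} b_n t^n$ solves \eqref{EqHeun} if and only if, for all $n \geq 0$,
\begin{multline*}
(n+1)(n+1-a)\, b_{n+1} - (1+x)\, n \Big( n - a + \frac{1}{2} \Big) b_n \\ + x \big( (n-1)(n-a) + s \big) b_{n-1} = B \, b_n ,
\end{multline*}
where $b_{-1} := 0$. The relations with $0 \leq n \leq a-1$ involve only $b_0, \dots, b_{a-1}$. Their left-hand sides define a tridiagonal $a \times a$ matrix; denote its characteristic polynomial by $\Phi(x,s,B) \in \F_p[x,s,B]$. By Lemma~\ref{LemLocal}, a dormant equation has a solution with $b_0 \neq 0$. Hence $B$ identifies the geometric generic fiber of $\D_{(u,a,h,h)}$ with a set of roots of $\Phi(x, s_u, B)$.

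The projective line is simply connected, and \eqref{EqBoundary} is \'etale over $x = 0, 1, \infty$. So its geometric monodromy group is generated by the inertia groups at the places above the points $x_0 \in \overline{\F}_p \setminus \{0,1\}$. Let $\sigma$ be an element of one of these groups. The roots of the monic polynomial $\Phi(x,s_u,B)$ are integral at the given place, and $\sigma$ does not change their reductions. Thus every root moved by $\sigma$ reduces to a multiple root of $\Phi(x_0,s_u,B)$. The number of such roots is at most $2 r_u$, where
\[
r_u := \deg \gcd \Big( \Phi(x_0,s_u,B), \ \frac{\partial \Phi}{\partial B}(x_0,s_u,B) \Big).
\]

Let $\Psi(s)$ be the discriminant of $\Phi(x_0,s,B)$ with respect to $B$. Up to sign, it is the determinant of a Sylvester matrix whose corank at $s = s_u$ is $r_u$. Hence $\Psi$ vanishes to order at least $r_u$ at $s_u$. By Lemma~\ref{LemDisc} below, $\sigma$ moves at most $2\sum_u r_u \leq 2 \deg \Psi = a(a-1)$ points.
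\end{proof}

It remains to supply the lemma invoked above.

\begin{lemma} \label{LemDisc}
For $x_0 \neq 0$, the polynomial $\Psi(s)$ is nonzero and has degree $a(a-1)/2$.
\end{lemma}

\begin{proof}
The characteristic polynomial of a tridiagonal matrix depends only on the diagonal entries and on the products of opposite off-diagonal entries. In our case the former do not involve $s$, and the latter are
\[
- x_0 (n+1)(a-1-n) \big( s + n(n+1-a) \big) \qquad (0 \leq n \leq a-2).
\]
Give $B$ weight $1$ and $s$ weight $2$. Then all terms of $\Phi(x_0,s,B)$ have weight at most $a$. Its part of weight $a$ is the characteristic polynomial of the tridiagonal matrix with zero diagonal and products $-x_0 s (n+1)(a-1-n)$. By Sylvester's classical evaluation of this determinant, that part equals
\[
\prod_{i=0}^{a-1} \Big( B - (a-1-2i) \sqrt{-x_0 s} \Big).
\]
Since $a < p$, its discriminant is a nonzero multiple of $s^{a(a-1)/2}$. This is the leading term of $\Psi$.
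\end{proof}

\subsection{Systems of blocks}

For large $a$, we shall use the following combinatorial fact instead.

\begin{prop} \label{PrPrimes}
Let $W$ be a $G_a$-invariant partition of $\Omega$ into at least two blocks. Then the order of the group induced by $G_a$ on $W$ is divisible by every odd prime $\ell \leq a$.
\end{prop}

\begin{proof}
Row $\ell$ is an $R$-orbit with $\ell$ elements, so its image in $W$ is an $R$-orbit with $1$ or $\ell$ elements. It suffices to exclude the first case. Suppose that row $\ell$ lies in a single block $\beta$. Then $R$ fixes $\beta$, so $\beta$ is a union of rows.

Let $c$ be the size of the $C$-orbit of $\beta$ in $W$. A column meeting $\beta$ maps onto this orbit with fibers of equal size. Hence exactly a proportion $1/c$ of its elements lie in $\beta$. Columns $a-\ell+1$ and $a-\ell+3$ meet row $\ell$, and they have $a-\ell+1$ and $a-\ell+3$ elements, respectively. So $c$ divides $2$. By Proposition~\ref{PrRows}, $c \neq 1$. Hence $c = 2$, and $a$ is even with $a \geq 4$.

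Let $v$ be the largest index of a column meeting $\beta$. This column has an even number of elements. Since $v$ is even and $p - v$ is odd, it follows that $v \leq p-a-1$. So column $v$ meets exactly the rows
\[
|v-a|+1, \ |v-a|+3, \ \dots, \ v+a-1 .
\]
Half of these $\min\{v,a\}$ rows lie in $\beta$. Therefore $\beta$ contains one of them, say row $u$, with
\[
u \geq |v-a| + \min\{v,a\} - 1 \geq v-1 .
\]
We then have
\[
-3 \leq u - (v+2) \leq a-3, \qquad a < u + (v+2) \leq 2v + a + 1 < 2p - a .
\]
As $a \geq 4$, this means that $(u, v+2) \in \Omega$. This point lies in $\beta$, contradicting the choice of $v$.
\end{proof}

\subsection{Primitive quotients}

We say that a primitive permutation group is {\bf of type $(m,b,r)$}, where $1 \leq b \leq m/2$, if it lies between $\Alt_m^r$ and $\Sym_m \wr \Sym_r$ and acts on the $r$-tuples of $b$-element subsets of $\{1, \dots, m\}$. We recall two results on the primitive groups that are not of this form.

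\begin{thm} \label{ThGroups}
Let $\Gamma$ be a primitive permutation group of degree $n$ that is not of type $(m,b,r)$ for any $m, b, r$.
\begin{itemize}
\item[(i)]
{\rm (Liebeck--Saxl, cf.~\cite{LS})} Every nontrivial element of $\Gamma$ moves at least $n/3$ points.
\item[(ii)]
{\rm (Mar\'oti, cf.~\cite[Theorem 1.1]{Mar})} Either $\sharp \Gamma \leq n^{1+\log_2 n}$, or $\Gamma$ is one of the Mathieu groups $M_{11}$, $M_{12}$, $M_{23}$, $M_{24}$.
\end{itemize}
\end{thm}

\begin{defi}
A primitive permutation group is called {\bf large} if it is of type $(m,b,r)$ with $m \geq 7$ and $b < \lfloor m/2 \rfloor$.
\end{defi}

\begin{prop} \label{PrPrim}
Suppose that $p > 3000$. Let $W$ be a $G_a$-invariant partition of $\Omega$ into at least two blocks on which $G_a$ induces a primitive group $\Gamma$. Then $\Gamma$ is large.
\end{prop}

\begin{proof}
First, we consider the case $a < p/7$. By Propositions~\ref{PrRows} and \ref{PrSupport}, some element of $G_a$ that moves at most $a(a-1)$ points of $\Omega$ has a nontrivial image $\sigma \in \Gamma$. The blocks have equal size, and a block that is moved consists of moved points. By \eqref{EqSize}, the proportion of elements of $W$ moved by $\sigma$ is therefore at most $2(a-1)/(p-a) < 1/3$. By Theorem~\ref{ThGroups}, (i), $\Gamma$ is of some type $(m,b,r)$.

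An element of $\Sym_m \wr \Sym_r$ outside $\Sym_m^r$ fixes a proportion at most $1/\binom{m}{b} \leq 1/2$ of the points. So $\sigma \in \Sym_m^r$, and one of its components sends some letter $i$ to a letter $j \neq i$. That component moves every subset containing exactly one of $i$ and $j$. Hence
\[
\frac{2b(m-b)}{m(m-1)} < \frac{1}{3} .
\]
The left-hand side is at least $2/m$, and it exceeds $1/2$ if $b = \lfloor m/2 \rfloor$. Thus $\Gamma$ is large.

Next, we consider the case $a > p/7$. The product of the primes up to $a$ exceeds $\exp(0.84\,a)$, since $a \geq 101$ (cf.~\cite[Theorem 10]{RS}). So Proposition~\ref{PrPrimes} gives $\log \sharp\Gamma > 0.12\,p - \log 2$. On the other hand, $n := \sharp W \leq p^2/8$, and for $p \geq 3000$ we have
\[
\big( 1 + \log_2 (p^2/8) \big) \cdot \log (p^2/8) < 0.12\,p - \log 2 .
\]
(At $p = 3000$ the left-hand side is less than $295$ and the right-hand side exceeds $359$; from there on the right-hand side grows faster.) Hence $\sharp \Gamma > n^{1+\log_2 n}$.

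By Bertrand's postulate and Proposition~\ref{PrPrimes}, $\sharp\Gamma$ has a prime divisor $\ell > p/14 > 200$. So $\Gamma$ is not a Mathieu group, and by Theorem~\ref{ThGroups}, (ii), it is of some type $(m,b,r)$. Since $r \leq \log_2 n < \ell$, we must have $m \geq \ell > p/14$. Then
\[
\binom{m}{\lfloor m/2 \rfloor} \geq 2^{\lfloor m/2 \rfloor} > p^2 > n,
\]
so $b < \lfloor m/2 \rfloor$. Thus $\Gamma$ is large in this case as well.
\end{proof}

\section{Curves without rational dormant opers} \label{S5}

We now construct a Galois element that has a fixed point on the level structures and none on the dormant opers. Theorems~\ref{ThB} and \ref{ThC} then follow from the Chebotarev density theorem.

\subsection{Simultaneous derangements}

\begin{prop} \label{PrDer}
Let $G$ be a finite group and $H$ a normal subgroup such that $G/H$ has no composition factor $\Alt_m$ with $m \geq 7$. Let $\{W_i\}_i$ be a finite family of $G$-sets, on each of which $G$ induces a large primitive group. Then every coset of $H$ contains an element that has no fixed point on any $W_i$.
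\end{prop}

\begin{proof}
Choose normal subgroups $H = H_0 \supsetneq H_1 \supsetneq \cdots \supsetneq H_N = 1$ of $G$ such that each $H_j/H_{j+1}$ is a minimal normal subgroup of $G/H_{j+1}$. By the assumption on $G/H$, the group $H$ acts nontrivially on every $W_i$. Let $j(i)$ be the largest $j$ for which $H_j$ acts nontrivially on $W_i$.

Starting from an element $g$ of the given coset, we multiply it successively by elements of $H_0, H_1, \dots, H_{N-1}$. Multiplication by an element of $H_j$ does not change the action on the $W_i$ with $j(i) < j$. So it suffices to prove the following claim: {\it for any $g \in G$ and any $j$, some element of $gH_j$ has no fixed point on any $W_i$ with $j(i) = j$.}

We may assume that such an $i$ exists, and we replace $G$ by $G/H_{j+1}$. Write $M := H_j/H_{j+1}$. If the action on $W_i$ is of type $(m, b_i, r)$, then $\Alt_m^r$ is the unique minimal normal subgroup of the induced group. So $M$ maps isomorphically onto it. In particular, $m$ and $r$ depend only on $j$.

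Let $M_1$ be a simple factor of $M$, and let $e$ be the size of its orbit under conjugation by $g$. For $x \in M_1$, conjugation by $(gx)^e$ induces the same automorphism of $M_1$ as conjugation by $g^e x$. Since $m \geq 7$, this automorphism is given by a unique permutation $\tau_x \in \Sym_m$, whose cycle type does not depend on the identification $M_1 \cong \Alt_m$. As $x$ varies, $\tau_x$ runs through a coset of $\Alt_m$ in $\Sym_m$. The cycle types $(m)$ and $(\lfloor m/2 \rfloor, \lceil m/2 \rceil)$ have opposite signs, so we can choose $x$ such that $\tau_x$ has one of them.

If $gx$ fixed a point of some $W_i$ with $j(i) = j$, then $\tau_x$ would preserve a subset of size $b_i$. This is impossible because $1 \leq b_i < \lfloor m/2 \rfloor$. The claim is proved.
\end{proof}

\subsection{The covering of level structures}

The level-$d$ structures are classified by a finite \'etale covering $\Lambda \to \M^\circ$.

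\begin{lemma} \label{LemLevel}
\begin{itemize}
\item[(i)]
Some connected component of $\Lambda$ is geometrically connected over $\F_p$.
\item[(ii)]
The function $\Ha$ vanishes to order exactly one along some prime divisor of $\M^\circ$.
\end{itemize}
\end{lemma}

\begin{proof}
First, we shall prove assertion (i). Since $\Lambda$ is normal and $\F_p$ is algebraically closed in $k := \F_p(\!(s)\!)$, it suffices to find a $k$-valued point of $\Lambda$. Consider the Tate curve $E_0$ over $k$ with parameter $s^{2d}$. Its $2$-torsion is rational, and $s$ defines a rational point $S$ of order $2d$. Choose $P \in E_0(k) \setminus \{O\}$ so close to $O$ that $2dP \neq O$ and $\varphi_S(P) \equiv 1 \pmod s$. Then $\varphi_S(P)$ is a $d$-th power in $k$.

Let $t$ be the coordinate on $E_0/\{\pm 1\}$ that takes the values $0$, $1$, $\infty$ at $O$, at a point of order $2$, and at $P$, respectively. Then $E_0$ has an equation $y^2 = c f(t)$ with $\lambda, \mu, c \in k$, and $c$ is a square because $P$ is rational. After rescaling $y$, we obtain the required point of $\Lambda$.

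Next, we shall prove assertion (ii). The morphism $\M_{0,5} \to \M_{0,4}$ forgetting $\infty$ is smooth and surjective. Along each of its geometric fibers, $P$ runs, up to sign, through the points of a fixed elliptic curve that are not $2$-torsion. So every fiber meets $\M^\circ$. \'Etale locally, $E$ is the pull-back of the Legendre family along this morphism. The assertion now follows from Igusa's theorem that the Hasse invariant of the Legendre family has $h$ simple zeros in $\M_{0,4}$ (cf.~\cite{Igu}).
\end{proof}

\subsection{Proof of the main results}

\begin{thm}[cf. Theorem~\ref{ThB}] \label{ThFree}
Suppose that $p > 3000$. Then there is $\epsilon > 0$, depending only on $p$ and $d$, such that the following holds for every sufficiently large power $q$ of $p$: at least $\epsilon q^2$ points of $\M^\circ(\F_q)$ lift to $\Lambda(\F_q)$ and do not lift to $Y_a(\F_q)$ for any $a = 1, \dots, h$.
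\end{thm}

\begin{proof}
Write $K := \F_p(\lambda,\mu)$. Let $K'/K$ be a finite Galois extension that splits the generic fibers of $\Lambda, Y_1, \dots, Y_h$, and let $\F'$ be its field of constants. Put $G := \mathrm{Gal}(K'/K)$ and $G^\circ := \mathrm{Gal}(K'/K\F')$. We regard the geometric generic fibers as $G$-sets and denote them again by $\Lambda$ and $Y_a$.

Let $H$ be the subgroup of $G^\circ$ acting trivially on $\Lambda$ and on $Y_1$; it is normal in $G$. By Lemma~\ref{LemOne}, its fixed field is obtained from $K(E[2d])$ by adjoining radicals and constants. So every nonabelian composition factor of $G/H$ is a subquotient of $\mathrm{GL}_2(\Z/2d\Z)$, hence of $\mathrm{PSL}_2(\F_\ell)$ for some prime $\ell$. Such a group has cyclic Sylow $3$-subgroups, so it is not $\Alt_m$ for any $m \geq 7$.

Now let $q$ be any power of $p$. By Lemma~\ref{LemLevel}, (i), there is a point of $\Lambda$ whose stabilizer in $G$ surjects onto $G/G^\circ$. Choose an element $g$ of this stabilizer inducing the $q$-th power map on $\F'$.

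By Lemma~\ref{LemOne}, $Y_1$ is the set of $h$-th roots of $\Ha$. Since $h \mid p-1$, the group $G$ acts on it through a character $\chi : G \to \F_p^\times$. Let $I \subseteq G^\circ$ be an inertia group at the divisor given by Lemma~\ref{LemLevel}, (ii). It acts trivially on $\Lambda$, and $\chi$ is nontrivial on it. After multiplying $g$ by an element of $I$, we may therefore assume that $\chi(g) \neq 1$. Then $g$ has no fixed point on $Y_1$.

For $2 \leq a \leq h$, the $G$-set $Y_a$ is transitive by Proposition~\ref{PrRows}. Choose a primitive quotient $W_a$ of it with at least two elements. The group induced on $W_a$ is large by Proposition~\ref{PrPrim}. By Proposition~\ref{PrDer}, after multiplying $g$ by an element of $H$, we may assume that $g$ has no fixed point on any $W_a$, and hence none on $Y_2, \dots, Y_h$. This last change does not affect the action of $g$ on $\F'$, $\Lambda$ or $Y_1$.

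Finally, let $U \subseteq \M^\circ$ be a dense open subscheme over which $K'/K$ and all the $Y_a$ are \'etale. The element $g$ induces the $q$-th power map on $\F'$. So the Chebotarev density theorem (that is, the Lang--Weil estimate \cite{LW} for the corresponding twist) provides at least $q^2/\sharp G - O(q^{3/2})$ points of $U(\F_q)$ whose Frobenius class contains $g$. The implied constant is independent of $q$, as $G$ is finite. Over each of these points, the fiber of $\Lambda$ has an $\F_q$-rational point and the fibers of $Y_1, \dots, Y_h$ have none.
\end{proof}

\begin{cor}[cf. Theorem~\ref{ThC}] \label{CorMain}
Suppose that $p > 3000$ and that $q$ is a sufficiently large power of $p$, in terms of $p$ and $d$. Then the following assertions hold.
\begin{itemize}
\item[(i)]
There exists $\xi \in \F_q(\!(t^{-1})\!)$ of degree $d$ over $\F_q(t)$ whose partial quotients have degree at most $2$.
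\item[(ii)]
There exists a cubic extension of $\F_q(t)$ inside $\F_q(\!(t^{-1})\!)$ in which every element outside $\F_q(t)$ is badly approximable.
\end{itemize}
\end{cor}

\begin{proof}
Assertion (i) follows from Theorems~\ref{ThFree} and \ref{ThCrit}.

For assertion (ii), take $\xi$ as in (i) for degree $3$, and let $\zeta \in \F_q(t,\xi) \setminus \F_q(t)$. The four elements $1, \xi, \zeta, \xi\zeta$ are linearly dependent over $\F_q(t)$. Hence $\zeta$ is the image of $\xi$ under an element of $\mathrm{PGL}_2(\F_q(t))$. Such a transformation changes the degrees of rational approximants and their orders of approximation by bounded amounts. So $\zeta$ is badly approximable.
\end{proof}

\end{document}
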